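\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Preconditioning for General Convex Functions\\ via the Secant-Nystr\"om Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nystr\"om preconditioning removes the large eigenvalues of a quadratic objective at a cost of about one matrix-vector product each. For other convex objectives, comparable guarantees have required a good starting point or control over how the Hessian varies. We show that neither is needed, and we determine the price of dropping them. Let $f$ be convex, with curvature bounded above by a positive semidefinite matrix $A$ and with a minimizer within distance $R$. Up to universal constants, the number of gradient evaluations that is necessary and sufficient for accuracy $\epsilon$ is
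\[
\inf_{L>0}\Big\{\sum\nolimits_i\ln_+\frac{\lambda_i(A)}{L}+R\sqrt{L/\epsilon}\Big\}.
\]
The upper bound is attained by one deterministic algorithm, Secant-Nystr\"om, which is told nothing about $A$. The lower bound holds for every $A$, even against randomized algorithms that know $A$ and may query Hessians. The formula contains the rates of Nesterov acceleration and of cutting plane methods, and it improves polynomially on both for heavy-tailed spectra. For example, the error after $N$ gradients is $O(\tr(A)R^2/N^3)$. We derive global guarantees for regularized convex objectives and for learning over Hilbert spaces with any smooth convex loss.
\end{abstract}

\section{Introduction}

The curvature of a learning problem is usually concentrated in relatively few directions, and low-rank preconditioners are designed to exploit this. Consider minimizing $\psi(x)+\lambda\|x\|^2$, where $\psi$ is a convex quadratic with Hessian $A$, and let $d_\lambda(A)=\tr(A(A+\lambda I)^{-1})$ be the effective dimension. A Nystr\"om approximation of rank $\tilde O(d_{\alpha\lambda}(A))$ lowers the condition number to $O(\alpha)$, after which $\tilde O(\sqrt\alpha)$ iterations suffice \citep{ftu23}. Here $\tilde O$ hides logarithmic factors. The total number of products with $A$ is therefore
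\begin{equation}\label{eq:quad}
\tilde O\Big(\min_{\alpha\ge1}\big\{d_{\alpha\lambda}(A)+\sqrt\alpha\big\}\Big),
\end{equation}
a bound that conjugate gradient also achieves \citep{al86}. When the spectrum is heavy-tailed, the best $\alpha$ is large. For this regime, \citet{gd25} introduced Block-Nystr\"om, which builds the preconditioner more cheaply by averaging many small Nystr\"om approximations.

Most training losses are not quadratic, and for them the theory is much weaker. The guarantee of \citet[Corollary 1]{gd25}, which builds on \citet{ylz20}, needs a Lipschitz Hessian and a starting point close to the minimizer. What one typically knows globally is only an \emph{upper} bound on the curvature. For a positive semidefinite (psd) matrix $A$, call a differentiable convex function $f:\R^n\to\R$ \emph{$A$-smooth} if
\begin{equation}\label{eq:smooth}
f(y)\le f(x)+\ip{\nabla f(x)}{y-x}+\tfrac12(y-x)^\top A(y-x)\qquad\text{for all }x,y.
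\end{equation}
For twice differentiable $f$, this means $\nabla^2f\preceq A$. Logistic and Huber regression satisfy \eqref{eq:smooth} with $A$ a multiple of the data covariance. Preconditioning with $A$ does not by itself help, because $f$ may be flat in directions where $A$ is large. Preconditioning with the current Hessian does not help either, because that Hessian may change arbitrarily within one step. This raises the following question.
\begin{quote}
\textit{Can every convex function be minimized as if its large curvature directions had been preconditioned away, and what does each such direction cost?}
\end{quote}

We answer this question for every spectrum. Write $\lambda_1\ge\dots\ge\lambda_n$ for the eigenvalues of $A$ and $\ln_+t=\max\{0,\ln t\}$. Define
\[
V(L)=\sum_{i=1}^n\ln_+\frac{\lambda_i}{L},\qquad\qquad \cC=\inf_{L>0}\Big\{V(L)+R\sqrt{L/\epsilon}\Big\}.
\]

\begin{theorem}[Optimal query complexity]\label{t:main}
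Let $A\in\R^{n\times n}$ be psd and $R,\epsilon>0$. Let $\mathcal F$ be the class of $A$-smooth convex functions that have a minimizer of norm at most $R$.
\begin{enumerate}
\item There is a deterministic algorithm that is given only $R$ and $\epsilon$ and, for every $f\in\mathcal F$, finds $x$ with $f(x)-\min f\le\epsilon$ using $O(1+\cC)$ evaluations of $f$ and $\nabla f$. The hidden constant is universal.
\item Any randomized algorithm that finds such an $x$ with probability at least $1/2$ for every $f\in\mathcal F$ needs at least $\cC/400-2$ queries in the worst case. This holds even if it knows $A$ and uses an arbitrary local oracle, such as one that returns Hessians.
\end{enumerate}
\end{theorem}

Put $\kappa=R^2/\epsilon$, and suppose that $\lambda_1\kappa\geq 2$. The two classical bounds for this class are $O(\sqrt{\lambda_1\kappa})$, by acceleration \citep{nesterov83}, and $O(n\ln(\lambda_1\kappa))$, by cutting planes \citep{levin65,newman65}. They correspond to the choices $L=\lambda_1$ and $L=1/\kappa$. Intermediate choices of $L$ give the following bounds.
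\begin{itemize}
\item \textit{Outliers.} For every $k$, we have $\cC\le k\ln(\lambda_1\kappa)+\sqrt{\lambda_{k+1}\kappa}+1$. The two costs add.
\item \textit{Bounded trace.} Since $V(L)\le\tr(A)/L$, we have $\cC=O((\kappa\tr A)^{1/3})$.
\item \textit{Polynomial decay.} If $\lambda_i=i^{-1/\gamma}$ and $n$ is large, then $\cC=\Theta(\kappa^{\gamma/(1+2\gamma)})$. Thus the optimal error after $N$ queries is $\Theta(R^2N^{-2-1/\gamma})$, where the classical accelerated rate is $R^2N^{-2}$.
\end{itemize}
For a quadratic, conjugate gradient pays one query for each eigenvalue above $L$. Theorem~\ref{t:main} says that a general convex function pays $\ln(\lambda_i/L)$ instead, and that nothing else is lost.

\paragraph{Construction} Suppose that a displacement $\delta$ changes the gradient by $h$. If $f$ is a quadratic with Hessian $A$, then $hh^\top/\ip h\delta=A\delta(\delta^\top A\delta)^{-1}\delta^\top A$ is a rank-one Nystr\"om approximation of $A$. For a general $A$-smooth function, it is still a lower bound on $A$. Our preconditioner is a sum of such blocks,
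\begin{equation}\label{eq:H}
H=LI+\sum\nolimits_j\frac{h_jh_j^\top}{\ip{h_j}{\delta_j}},
\end{equation}
and a block is added whenever a preconditioned gradient step overshoots. We use $H$ inside an accelerated method whose momentum point is the mean of a Gaussian distribution restricted to a polyhedron. When this distribution is too wide along the current gradient, we cut the polyhedron instead of taking a step.

\paragraph{Key technical insights} Two observations lead to the sharp bound.
\begin{enumerate}
\item \textit{Only the determinant of the preconditioner matters.} The matrix $H$ need not be a spectral approximation of $A+LI$ or of any Hessian. Each overshoot multiplies $\det H$ by at least $4$, while the constraint \eqref{eq:smooth} limits $\ln\det(H/L)$ to $2V(L)$. The rest of the analysis pays for $H$ only through this quantity.
\item \textit{Cutting and acceleration share one potential.} We replace the minimum value in Nesterov's estimate sequence by the logarithm of a Gaussian integral. A cut decreases this integral by a constant factor. To bound the integral from below, we do not look for a ball around the minimizer that survives all the cuts, since that would make the bound depend on the whole tail of the spectrum. We use \v Sid\'ak's inequality, which charges a small constant per cut in any dimension.
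\end{enumerate}

\subsection{Application: Preconditioning regularized convex objectives}

Restarting the algorithm extends \eqref{eq:quad} from quadratics to all convex functions.

\begin{corollary}[Global preconditioning]\label{c:reg}
Let $F(x)=\psi(x)+\lambda\|x\|^2$, where $\lambda>0$ and $\psi$ is convex and $A$-smooth for an unknown $A$. Given $\lambda$, any starting point $x_0$, a bound $\Delta\ge F(x_0)-\min F$, and $\epsilon\in(0,1/2]$, we can find $x$ with $F(x)-\min F\le\epsilon\Delta$ using
\[
O\Big(\min_{\alpha\ge1}\big\{V(\alpha\lambda)+\sqrt\alpha\big\}\cdot\log(1/\epsilon)\Big)
\]
evaluations of $\psi$ and $\nabla\psi$. Here $V(\alpha\lambda)\le2\,d_{\alpha\lambda}(A)\ln_+\frac{\lambda_1}{\alpha\lambda}$.
\end{corollary}

No Hessians are evaluated, the starting point is arbitrary, and the best $\alpha$ is found automatically. The bound is optimal up to the factor $\log(1/\epsilon)$; see Section~\ref{s:apps}. It complements the local guarantee for Block-Nystr\"om, which uses fewer gradients when its assumptions hold and entries of the Hessian are cheap to compute.

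\subsection{Application: Learning over Hilbert spaces}

Let $(x_i,y_i)_{i=1}^n$ be i.i.d.\ samples, where the $x_i$ are bounded elements of a Hilbert space with second moment operator $\Sigma$. Assume the usual capacity condition, $\tr(\Sigma(\Sigma+tI)^{-1})\le c_\gamma t^{-\gamma}$ for all $t>0$, where $\gamma\in(0,1]$.

\begin{corollary}[General smooth losses]\label{c:learn}
Let $\phi(\cdot,y)$ be convex and nonnegative, with a $1$-Lipschitz derivative. For $\lambda\in(0,1]$, let
\[
F(w)=\frac1n\sum_{i=1}^n\phi(\ip w{x_i},y_i)+\lambda\|w\|^2.
\]
For $\epsilon\in(0,1/2]$, we can find $w$ with $F(w)-\min F\le\epsilon F(0)$ using an expected number
$O\big(\lambda^{-\gamma/(1+2\gamma)}\log(1/\epsilon)\big)$
of evaluations of $F$ and $\nabla F$. The constant depends only on $\gamma$ and $c_\gamma$.
\end{corollary}

The standard bound for acceleration is $O(\lambda^{-1/2}\log(1/\epsilon))$ evaluations. In the unattainable setting studied by \citet{gd25}, the regularizer can be as small as about $1/n$. There, Corollary~\ref{c:learn} reduces the number of full gradients from $\tilde O(n^{1/2})$ to at most $\tilde O(n^{1/3})$.

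\subsection{Background and further related work}

For quadratics, the effect of outlying eigenvalues is well understood. Besides the classical upper bounds \citep{al86}, there are recent matrix-vector lower bounds against randomized algorithms \citep{dem26,shamir26}, and near-optimal running times when the matrix is available explicitly \citep{ds26}.

The work closest to ours is that of \citet{liu23}. They obtain rates governed by eigenvalue decay for quadratics, including the exponent $1/3$ under a trace bound. Their results for other functions rely on a Lipschitz Hessian, as do those of \citet{dsj24} and the quasi-Newton rates of \citet{jm23}. The first two of these works restrict the spectrum of each Hessian separately rather than through one matrix $A$, so their setting neither contains ours nor is contained in it. Other global guarantees assume generalized self-concordance \citep{mbr19}, involve constants that measure the variation of the Hessian \citep{promise}, or require $f$ to be separable across orthogonal subspaces \citep{kelner22}. If the ill-conditioned subspace is known, one can nest a cutting plane method with an accelerated method \citep{gladin21}, but the two costs then multiply. \citet{bl16} combine geometric and gradient methods with a similar aim. To our knowledge, neither half of Theorem~\ref{t:main} was known for general spectra.

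We borrow several ideas. The update in \eqref{eq:H} is the positive term of the BFGS update, and log-determinant potentials for such updates go back to \citet{bn89}. The pattern of either making progress or improving a low-rank model is used for matrix games by \citet{kos25}. Comparing a Gaussian prior with a narrower Gaussian is standard in online learning \citep{kn04}. Our lower bound combines the nested boxes of \citet{ny83}, the smoothed maximum of \citet{gn15}, and hidden random signs as in \citet{bgp17}.

\section{Preliminaries}

We write $\|v\|_M^2=v^\top Mv$ and use $\preceq$ for the Loewner order. Throughout, $x^*$ is a minimizer of $f$ with $\|x^*\|\le R$, and $f^*=f(x^*)$. An oracle is \emph{local} if it gives the same answer at $x$ for any two functions that agree in a neighborhood of $x$.

The first lemma is the co-coercivity inequality in matrix form. Its short proof is in Appendix~\ref{a:aux}.

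\begin{lemma}\label{l:coco}
Let $f$ be convex and $A$-smooth, and let $h=\nabla f(y)-\nabla f(y-\delta)$. Then $hh^\top\preceq\ip h\delta A$. In particular, $\|\nabla f(0)\|\le\lambda_1R$.
\end{lemma}

We use two known results from probability. Recall that one-dimensional marginals of log-concave distributions are log-concave.

\begin{lemma}[{\citealp[Section 5]{lv07}}]\label{l:lc}
Let $\xi$ be a real log-concave random variable with mean $0$ and variance $1$. Then its density is at most $1$, $\Pr(\xi\ge0)\ge1/e$, and $\Pr(|\xi|>t)\le e^{1-t}$ for all $t>0$.
\end{lemma}

Integrating the tail bound gives $\E e^{|\xi|/2}\le2\sqrt e$.

\begin{lemma}[\citealp{sidak67}]\label{l:sidak}
If $(X_1,\dots,X_m)$ is a centered Gaussian vector and $t_1,\dots,t_m>0$, then $\Pr(|X_j|\le t_j\text{ for all }j)\ge\prod_j\Pr(|X_j|\le t_j)$.
\end{lemma}

\section{Analysis of Secant-Nystr\"om}

We first describe a single run of the algorithm. We then bound the number of preconditioner updates, analyze the other steps with one potential, and prove the first part of Theorem~\ref{t:main}.

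A run depends on an integer $N\ge1$, which is a guess for $\cC$. If $\nabla f(0)=0$, we return $0$. Otherwise, set
\[
L=\frac{\epsilon N^2}{R^2},\qquad\sigma^2=\frac{R^2}N,\qquad\theta=\frac1{200},\qquad b_*=\frac{\theta}{12\sigma^2L},\qquad b_0=\frac1{R\|\nabla f(0)\|}.
\]
The state consists of a point $x$, a weight $b$, a matrix $H$, a polyhedron $K$, and an affine function $\ell$. Initially $x=0$, $b=b_0$, $H=LI$, $K=\R^n$ and $\ell=0$. Let $\varphi$ be the density of $\mathcal N(0,\sigma^2I)$. The state defines a log-concave density $p$ by
\[
Z=\int_Ke^{-\ell(u)}\varphi(u)\,du,\qquad p(u)=Z^{-1}\,\mathbf 1_K(u)\,e^{-\ell(u)}\varphi(u).
\]
Let $\bar u$ be the mean of $p$, and let $\sd(v)$ be the standard deviation of $\ip vu$ under $p$.

\medskip\noindent\textbf{One iteration.} Let $z=\bar u$, and compute
\[
a=\sqrt{b\,b_*},\quad y=\frac{bx+az}{b+a},\quad g=\nabla f(y),\quad\delta=\tfrac16H^{-1}g,\quad y'=y-\delta,\quad g'=\nabla f(y').
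\]
Let $s=\sd(g)$, and perform the first of the following steps that applies.
\begin{enumerate}
\item \textit{Nystr\"om step.} If $\ip{g'}\delta<\frac12\ip g\delta$, set $h=g-g'$ and $H\leftarrow H+hh^\top/\ip h\delta$.
\item \textit{Descent step.} If $b\,(f(x)-f(y'))\ge\theta$, set $x\leftarrow y'$.
\item \textit{Cut.} If $as>\frac12$, set $K\leftarrow K\cap\{u:a\ip g{u-z}\le2\theta\}$.
\item \textit{Accelerated step.} Set $\ell\leftarrow\ell+a\big(f(y)+\ip g{\cdot-y}\big)$, $b\leftarrow b+a$ and $x\leftarrow y'$.
\end{enumerate}
Let $T_{\rm nys},T_{\rm des},T_{\rm cut},T_{\rm acc}$ count the steps of each kind so far. The run stops and returns $x$ as soon as $\Gamma\le\epsilon b$, where
\[
\Gamma=1+\frac N2+\frac12\ln\det(H/L)+\frac54T_{\rm acc}.
\]

Each iteration makes two queries, at $y$ and $y'$. Exact moments are not required. The analysis uses only that
\begin{equation}\label{eq:tol}
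|\ip v{z-\bar u}|\le\sd(v)/20\ \text{ for all }v,\qquad\qquad\sd(g)\le s\le2\sd(g).
\end{equation}

\subsection{Learning the curvature from secants}

\begin{lemma}\label{l:nys}
At all times, $T_{\rm nys}\le V(L)/\ln2$ and $\ln\det(H/L)\le2V(L)$. Every iteration that is not a Nystr\"om step satisfies
\begin{equation}\label{eq:descent}
f(y')\le f(y)-\tfrac1{12}\|g\|_{H^{-1}}^2.
\end{equation}
\end{lemma}

\begin{proof}
Note that $\ip g\delta=\frac16\|g\|_{H^{-1}}^2$ and $\|\delta\|_H^2=\frac1{36}\|g\|_{H^{-1}}^2$. If the test in step~1 does not apply, convexity gives $f(y')\le f(y)-\ip{g'}\delta\le f(y)-\frac12\ip g\delta$, which is \eqref{eq:descent}.

In a Nystr\"om step, $\ip h\delta>\frac12\ip g\delta=3\|\delta\|_H^2$. By Cauchy--Schwarz, $\det H$ is multiplied by
\[
1+\frac{\|h\|_{H^{-1}}^2}{\ip h\delta}\ge1+\frac{\ip h\delta}{\|\delta\|_H^2}>4.
\]
After $m$ such steps, we therefore have $\det(H/L)\ge4^m$.

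By Lemma~\ref{l:coco}, each block added to $H$ is a rank-one psd matrix that is $\preceq A$. Hence $H=LI+A^{1/2}UU^\top A^{1/2}$ for some $U\in\R^{n\times m}$ whose columns have norm at most $1$. Let $B$ be the positive part of $A/L-I$, so that $A/L\preceq I+B$ and $\det(I+B)=e^{V(L)}$. With $S=I+U^\top U$,
\begin{align*}
\det(H/L)=\det(I+U^\top AU/L)&\le\det(S+U^\top BU)\\
&=\det(S)\det(I+B^{1/2}US^{-1}U^\top B^{1/2})\le2^me^{V(L)}.
\end{align*}
The last step uses Hadamard's inequality for $S$, and $US^{-1}U^\top\preceq I$. Comparing the two bounds gives $2^m\le e^{V(L)}$, and both claims follow.
\end{proof}

\subsection{Combining cuts with acceleration}

The potential is $\Psi=bf(x)+\ln Z$. We bound it from above by following the steps, and from below by looking near $x^*$.

\begin{lemma}\label{l:upper}
At all times, $\Psi\le b_0f(0)+\frac54T_{\rm acc}-\theta\,T_{\rm des}-\ln(4/3)\,T_{\rm cut}$.
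\end{lemma}

\begin{proof}
Initially $\Psi=b_0f(0)$. A Nystr\"om step leaves $\Psi$ unchanged, and a descent step decreases it by at least $\theta$. For the other two steps we may assume that $g\neq0$. (If $g=0$, there is no cut, and the expectation in the display below equals $1$.) Let $\xi=\ip g{u-\bar u}/\sd(g)$ for $u\sim p$, so that Lemma~\ref{l:lc} applies to $\xi$.

In a cut, \eqref{eq:tol} gives $a\sd(g)>\frac14$. The removed region contains the event $\xi>\frac1{20}+8\theta$. Its probability is at least $\frac1e-\frac1{20}-\frac1{25}>\frac14$. So $Z$ is multiplied by at most $\frac34$.

In an accelerated step, $a\sd(g)\le\frac12$. Let $\ell_y(u)=f(y)+\ip g{u-y}$. Then $\ln Z$ changes by
\[
-a\ell_y(z)+\ln\E_pe^{-a\ip g{u-z}}\le-a\ell_y(z)+\tfrac1{40}+\ln\E e^{|\xi|/2}\le-a\ell_y(z)+\tfrac54.
\]
By convexity, the definition of $y$, and \eqref{eq:descent},
\[
bf(x)+a\ell_y(z)\ge b\ell_y(x)+a\ell_y(z)=(b+a)f(y)\ge(b+a)f(y').
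\]
So $\Psi$ increases by at most $\frac54$.
\end{proof}

\begin{lemma}\label{l:lower}
At all times, $\ln Z\ge-(b-b_0)f^*-\frac N2-\frac12\ln\det(H/L)+\ln(0.95)\,T_{\rm cut}$. In particular, $Z>0$.
\end{lemma}

\begin{proof}
We first show that each cut passes at a distance from $x^*$. Fix one cut, and let all symbols refer to its iteration. Put $D=\theta-b(f(x)-f(y))$. The test in step~2 failed, so \eqref{eq:descent} gives $D>\frac b{12}\|g\|_{H^{-1}}^2$. By convexity and the identity $a(y-z)=b(x-y)$,
\[
a\ip g{x^*-z}=a\ip g{x^*-y}+b\ip g{x-y}\le0+b(f(x)-f(y))=\theta-D.
\]
Hence $x^*+v$ survives this cut whenever $|a\ip gv|\le\theta+D$. Since $a^2=\theta b/(12\sigma^2L)$,
\begin{equation}\label{eq:slack}
\theta+D\ge2\sqrt{\theta D}\ge2a\sigma\sqrt L\,\|g\|_{H^{-1}}.
\end{equation}

Now let $H$ denote the current preconditioner, which dominates all the earlier ones. Let $\Omega$ be the intersection of the slabs $\{v:|a\ip gv|\le\theta+D\}$ over all cuts so far. This set is symmetric, and $x^*+\Omega\subseteq K$. Let $\tilde\varphi$ be the density of $\mathcal N(0,\sigma^2LH^{-1})$. By \eqref{eq:slack}, each slab extends at least two standard deviations on each side under $\tilde\varphi$, so it has probability at least $0.95$. Lemma~\ref{l:sidak} gives $\int_\Omega\tilde\varphi\ge0.95^{T_{\rm cut}}$. Since $H\succeq LI$, we also have $\varphi\ge\det(H/L)^{-1/2}\tilde\varphi$ pointwise.

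Finally, because $\ell$ is affine, there is a vector $c$ such that
\[
e^{-\ell(x^*+v)}\varphi(x^*+v)=e^{-\ell(x^*)-\|x^*\|^2/(2\sigma^2)}\,e^{\ip cv}\varphi(v).
\]
By symmetry, $\int_\Omega e^{\ip cv}\varphi(v)\,dv\ge\int_\Omega\varphi$. To finish, note that $\ell(x^*)\le(b-b_0)f^*$ by convexity, and that $\|x^*\|^2/\sigma^2\le N$.
\end{proof}

We have $b_0(f(0)-f^*)\le1$ and $\ln(4/3)+\ln(0.95)>\frac15$. The two lemmas therefore give, at all times,
\begin{equation}\label{eq:master}
b\,(f(x)-f^*)+\theta\,T_{\rm des}+\tfrac15T_{\rm cut}\le\Gamma.
\end{equation}

\subsection{Proof of Theorem \ref{t:main}, part 1}

By \eqref{eq:master}, any run that stops returns a point with $f(x)-f^*\le\epsilon$, whatever the value of $N$. We show that a run with $N>\cC$ stops within $C_0N$ iterations, for a universal constant $C_0$.

If $N>\cC$, there is $L'$ with $V(L')\le N$ and $L'\le\epsilon N^2/R^2=L$. Since $V$ is nonincreasing, $V(L)\le N$. Lemma~\ref{l:nys} then gives $T_{\rm nys}\le2N$ and $\Gamma\le\frac52N+\frac54T_{\rm acc}$.

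Let $\rho=b/b_*$, and note that $b_*=1/(2400\epsilon N)$. An accelerated step replaces $\rho$ by $\rho+\sqrt\rho$. By Lemma~\ref{l:coco} and the bound $\lambda_1/L\le e^{V(L)}$, the initial value satisfies
\[
\rho\ge\frac{\epsilon N}{\lambda_1R^2}=\frac L{\lambda_1N}\ge\frac{e^{-N}}N\ge2^{-3N}.
\]
While $\rho\le1$, each accelerated step at least doubles $\rho$. Once $\rho\ge1$, each one increases $\sqrt\rho$ by at least $1/(1+\sqrt2)>\frac25$. After $3N+T$ accelerated steps, we thus have
\[
\epsilon b\ge\frac{T^2}{15000N}\qquad\text{and}\qquad\Gamma\le\frac{25}4N+\frac54T.
\]
The stopping condition holds when $T=20000N$. Consequently $T_{\rm acc}=O(N)$ and $\Gamma=O(N)$ throughout the run. By \eqref{eq:master}, $T_{\rm des}+T_{\rm cut}=O(N)$ as well.

The full algorithm performs runs with $N=1,2,4,\dots$, and abandons each run after $C_0N$ iterations. It succeeds no later than at the first $N>\cC$, so it makes $O(1+\cC)$ queries in total. \hfill$\square$

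\begin{remark}[Work between queries]
Our theorems count queries, and we have not optimized the constants or the arithmetic. The matrix $H^{-1}$ can be applied with the Woodbury formula. After $Q$ queries, $p$ is the product of a fixed Gaussian on the orthogonal complement of the observed gradients and an explicit log-concave density in dimension at most $Q$. The remaining work is to estimate the moments of this density to the constant accuracy \eqref{eq:tol}. This is the task for which random walk samplers are used in cutting plane methods \citep{bv04,lv07}. The dimension $n$ enters only through $O(nQ)$ operations per iteration.
\end{remark}

\section{A Matching Lower Bound}

This section proves part 2 of Theorem~\ref{t:main}. The hard function hides its minimizer inside a sequence of nested boxes. Coordinate $i$ takes part in about $\ln(\lambda_i/L)$ of the nesting stages, and each query reveals only a constant number of hidden signs on average.

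We may assume that $A$ is diagonal. Put $L_k=160k^2\epsilon/R^2$, and let $k$ be the largest index with $\lambda_k\ge L_k$. If there is none, then $\cC<13$ and there is nothing to prove. For $i\le k$, let
\[
m_i=1+\Big\lfloor\frac{\ln(\lambda_i/L_k)}{2\ln128}\Big\rfloor,\qquad M=\sum_{i\le k}m_i.
\]
Then $k\le M$ and $V(L_{k+1})\le\sum_{i\le k}\ln(\lambda_i/L_k)\le10M$. Taking $L=L_{k+1}$ gives
\begin{equation}\label{eq:CM}
\cC\le10M+13(k+1)\le23M+13.
\end{equation}

\subsection{The hard function}

There are $J=m_1$ stages. Stage $r$ involves the coordinates $I_r=\{i\le k:m_i>J-r\}$ and has the parameters
\[
\beta_r=128^{J-r}\sqrt{40k\epsilon},\qquad w_r=\frac{\beta_r}{20k},\qquad\Delta_r=w_r\beta_r=20k\,w_r^2.
\]
In particular, $\Delta_J=2\epsilon$. Set $v_1=0$ and $v_{r+1}=v_r-\Delta_r/2$.

A \emph{slot} is a pair $(r,i)$ with $i\in I_r$, so there are $M$ slots. Each slot has $2k$ \emph{cells} $(s,t)\in\{\pm1\}\times\{1,\dots,k\}$. One cell $(s_{r,i},t_{r,i})$ of each slot is chosen to be its \emph{secret}, uniformly and independently. Define centers in $\R^k$ by $c_1=0$ and $c_{r+1}=c_r-\beta_r\sum_{i\in I_r}s_{r,i}e_i$. To each cell we attach an affine function, and to each stage a wall:
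\[
P_{r,i,s,t}(u)=v_r+w_r\,s\,(u_i-c_{r,i})-5tw_r^2,\qquad W_r(u)=v_r+2w_r\|u-c_r\|_\infty-4\Delta_r.
\]
The \emph{pieces} of stage $r$ are $W_r$ and the affine functions of its secret cells. Let $G$ be the maximum of all pieces, and define
\[
\tilde f(q)=\min_u\Big\{G(u)+\tfrac12\|q-u\|^2\Big\},\qquad f(x)=\tilde f\big(\sqrt{\lambda_1}x_1,\dots,\sqrt{\lambda_k}x_k\big).
\]
The Moreau envelope $\tilde f$ is convex and $I$-smooth, and it has the same minimizers and minimum as $G$. Hence $f$ is $A$-smooth. The point $u(q)$ attaining the minimum is continuous in $q$, and it is characterized by $q-u(q)\in\partial G(u(q))$.

Let $B_r=\{u:\|u-c_r\|_\infty\le4\beta_r\}$. The next lemma is verified in Appendix~\ref{a:geom}. Its last part shows that $f\in\mathcal F$.

\begin{lemma}\label{l:geom}
The following statements hold for every choice of secrets.
\begin{enumerate}
\item[(a)] Outside $B_r$, the wall $W_r$ strictly exceeds the affine pieces of stage $r$ and all pieces of later stages.
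\item[(b)] On $B_r$, the wall $W_r$ strictly exceeds all pieces of earlier stages, and all pieces of later stages are at most $v_r-\frac{13}{32}\Delta_r$.
\item[(c)] We have $\min G\le v_J-\Delta_J$, and $G$ has a minimizer $u^*$ with $\sum_{i\le k}(u^*_i)^2/\lambda_i\le R^2$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{t:main}, part 2}

Suppose that an algorithm makes $T$ queries. Treat its output as query $T+1$, and fix its random bits. We simulate the oracle by \emph{probing} cells. A probe tells us whether a cell is the secret of its slot, and if so it is a \emph{hit}. A slot becomes \emph{exposed}, and its secret is revealed, as soon as it is hit or has received $k$ probes. Call a cell \emph{open} if it is unprobed and its slot is unexposed. Given all earlier outcomes, the secret of an unexposed slot is uniform on its open cells. So every probe of an open cell hits with conditional probability between $\frac1{2k}$ and $\frac1k$.

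A query, written as $q\in\R^k$ in the rescaled coordinates, is processed in two phases.
\begin{enumerate}
\item Let $r$ be the first stage that has an unexposed slot, so that $c_r$ is known. Probe the open cell of stage $r$ whose affine function is largest at $q$. Repeat, updating $r$ as needed, until there is a hit or all $M$ slots are exposed.
\item If there was a hit, let $r$ be its stage, let $P$ be its affine function, and put $\nu=P(q)$. Probe open cells of stage $r$ whose value at $q$ is at least $\nu-4w_r^2$, until none is left.
\end{enumerate}
An unexposed slot has received fewer than $k$ probes, so it has an open cell with $s(q_i-c_{r,i})\ge0$. Therefore
\begin{equation}\label{eq:nu}
\nu\ge v_r-5kw_r^2=v_r-\Delta_r/4.
\end{equation}

\paragraph{The probes determine the answer} This is clear if all slots are exposed, so suppose that phase 1 ended with a hit. Call a piece \emph{hidden} if it belongs to a stage after $r$, or to a slot of stage $r$ that is still unexposed after phase 2. We claim that no hidden piece attains the maximum $G(u)$ at $u=u(q)$.

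Suppose that one does. Then $u\in B_r$ by Lemma~\ref{l:geom}(a), and by part (b) no piece of an earlier stage attains the maximum. All subgradients of $G$ at $u$ thus have norm at most $2w_r$, and so $\|q-u\|\le2w_r$. The affine pieces of stage $r$ then differ by at most $2w_r^2$ between $q$ and $u$. In particular, $P(u)\ge\nu-2w_r^2$. A hidden piece of stage $r$ is less than $\nu-4w_r^2$ at $q$, so it is less than $P(u)$ at $u$. By part (b) and \eqref{eq:nu}, a piece of a later stage is at most
\[
v_r-\tfrac{13}{32}\Delta_r<v_r-\tfrac14\Delta_r-\tfrac1{10}\Delta_r\le P(u).
\]
This contradiction proves the claim.

By continuity, the claim also holds at $u(q')$ for all $q'$ near $q$. Hence, near $q$, the function $\tilde f$ equals the Moreau envelope of the maximum of the pieces that are not hidden. Those pieces are known from the probes, so the probes determine the answer of any local oracle.

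\paragraph{A query that ends with a hit is suboptimal} We have $G\ge P$, and the envelope of $P$ is $P-w_r^2/2$. By \eqref{eq:nu},
\[
\tilde f(q)\ge\nu-\tfrac12w_r^2\ge v_r-\tfrac{11}{40}\Delta_r\ge v_J-\tfrac{11}{40}\Delta_J.
\]
By Lemma~\ref{l:geom}(c), the error at $q$ is at least $\frac{29}{40}\Delta_J>\epsilon$. So the algorithm can succeed only if all $M$ slots are exposed after $T+1$ queries.

\paragraph{Few slots are exposed} Phase 1 makes at most $2k$ probes in expectation. The cells probed in phase 2 have values in $[\nu-4w_r^2,\nu]$. Cells with the same slot and sign have values at least $5w_r^2$ apart, so phase 2 makes at most $2k$ probes. The expected total number of probes is therefore at most $4k(T+1)$.

The expected number of hits is at most $1/k$ times this total. The same bound holds for the expected number of slots that receive $k$ probes. Thus at most $8(T+1)$ slots are exposed in expectation. By Markov's inequality, the algorithm succeeds with probability at most $8(T+1)/M$. For this to be at least $\frac12$, we need $T\ge M/16-1$, and \eqref{eq:CM} then gives $T\ge\cC/400-2$. \hfill$\square$

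\section{Regularized Objectives and Learning}\label{s:apps}

An eigenvalue above $t$ contributes at least $\frac12$ to $d_t(A)$. Therefore
\begin{equation}\label{eq:Vd}
V(L)=\int_L^\infty\#\{i:\lambda_i>t\}\,\frac{dt}t\le2\int_L^{\max\{L,\lambda_1\}}d_t(A)\,\frac{dt}t\le2\,d_L(A)\ln_+\frac{\lambda_1}L.
\end{equation}

\paragraph{Proof of Corollary \ref{c:reg}} The function $F$ is $(A+2\lambda I)$-smooth, and its minimizer $x^*$ satisfies $F(x)-F(x^*)\ge\lambda\|x-x^*\|^2$. Suppose that the current point has error at most $\Delta'$. Apply Theorem~\ref{t:main} with the origin at this point, radius $\sqrt{\Delta'/\lambda}$, and accuracy $\Delta'/2$. For any $\alpha\ge1$, take $L=(\alpha+2)\lambda$ in the definition of $\cC$. Since
\[
\ln_+\frac{\lambda_i+2\lambda}{(\alpha+2)\lambda}\le\ln_+\frac{\lambda_i}{\alpha\lambda},
\]
the error bound is halved after $O(V(\alpha\lambda)+\sqrt\alpha)$ queries. Repeat this $\lceil\log_2(1/\epsilon)\rceil$ times. The stated bound on $V(\alpha\lambda)$ is \eqref{eq:Vd}. \hfill$\square$

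\paragraph{Discussion} Let $f\in\mathcal F$ and $\lambda=\epsilon/(2R^2)$. Any point that minimizes $f+\lambda\|\cdot\|^2$ to additive error $\epsilon/2$ also minimizes $f$ to error $\epsilon$. For these parameters,
\[
\cC\ge\tfrac1{\sqrt2}\min_{\alpha\ge1}\big\{V(\alpha\lambda)+\sqrt\alpha\big\}-1.
\]
By part 2 of Theorem~\ref{t:main}, the factor in front of the logarithm in Corollary~\ref{c:reg} is therefore necessary, up to constants, for any high-accuracy method.

\paragraph{Proof of Corollary \ref{c:learn}} We may work in the span of the $x_i$, which is finite-dimensional. The empirical loss is $A$-smooth for $A=\frac1n\sum_ix_i\otimes x_i$, and $\Delta=F(0)$ bounds the initial error. The map $A\mapsto d_t(A)$ is concave and $\E A=\Sigma$, so $\E\,d_t(A)\le c_\gamma t^{-\gamma}$. By \eqref{eq:Vd},
\[
\E\,V(L)\le2\int_L^\infty c_\gamma t^{-\gamma}\,\frac{dt}t=\frac{2c_\gamma}\gamma L^{-\gamma}.
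\]
Now apply Corollary~\ref{c:reg} with $\alpha=\lambda^{-2\gamma/(1+2\gamma)}$. For this choice, both $(\alpha\lambda)^{-\gamma}$ and $\sqrt\alpha$ equal $\lambda^{-\gamma/(1+2\gamma)}$. \hfill$\square$

\section{Conclusions}

We determined, up to universal constants, the query complexity of convex minimization under any fixed matrix bound on the curvature. The trade-off between rank and condition number that governs Nystr\"om preconditioning for quadratics holds globally for all convex functions, with a logarithmic charge for each large eigenvalue. Gradients alone attain it, and Hessians cannot improve it. The main open problem is to reach the same bound with only low-rank linear algebra between queries, in place of log-concave moment estimation.

\appendix

\section{Auxiliary lemmas}\label{a:aux}

\paragraph{Proof of Lemma \ref{l:coco}} Put $y'=y-\delta$. The function $f-\ip{\nabla f(y')}\cdot$ is $A$-smooth, is minimized at $y'$, and has gradient $h$ at $y$. Comparing its values at $y'$ and $y-v$ gives, for every $v$,
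\[
f(y)-f(y')-\ip{\nabla f(y')}\delta\ge\ip hv-\tfrac12\|v\|_A^2.
\]
Exchange the roles of $y$ and $y'$, replace $v$ by $-v$, and add the two inequalities. This gives $\ip h\delta\ge2\ip hv-\|v\|_A^2$ for every $v$. Optimizing over the scale of $v$ yields $\ip hv^2\le\ip h\delta\|v\|_A^2$, which is the first claim. Taking $v=h$ gives $\|h\|\le\lambda_1\|\delta\|$. Applying this to the points $0$ and $x^*$ proves the second claim. \hfill$\square$

\section{Proof of Lemma \ref{l:geom}}\label{a:geom}

Since $\|c_{r+1}-c_r\|_\infty=\beta_r$ and $\beta_{r+1}=\beta_r/128$, the boxes $B_r$ are nested. Moreover, $\|c_{r'}-c_r\|_\infty\le2\beta_r$ for all $r'\ge r$. Every piece of stage $r$ is $2w_r$-Lipschitz in the $\ell_\infty$ norm.

\paragraph{Later stages} For $r'>r$, a piece of stage $r'$ is at most
\begin{align}
v_{r'}+2w_{r'}\|u-c_{r'}\|_\infty&\le v_r-\frac{\Delta_r}2+\frac{w_r}{64}\big(\|u-c_r\|_\infty+2\beta_r\big)\nonumber\\
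&=v_r-\frac{15}{32}\Delta_r+\frac{w_r}{64}\|u-c_r\|_\infty.\label{eq:later}
\end{align}
So these pieces, like the affine pieces of stage $r$, are at most $v_r+w_r\|u-c_r\|_\infty$. The wall $W_r$ exceeds this quantity by $w_r(\|u-c_r\|_\infty-4\beta_r)$, which proves (a). On $B_r$, the bound \eqref{eq:later} is at most $v_r-\frac{13}{32}\Delta_r$. This is the second half of (b).

\paragraph{Earlier stages} By the definition of $c_{j+1}$, every piece of stage $j$ is at most $v_j-\Delta_j$ at $c_{j+1}$. On $B_{j+1}$, it is therefore at most
\[
v_j-\Delta_j+8w_j\beta_{j+1}=v_j-\tfrac{15}{16}\Delta_j.
\]
The sequence $v_r-4\Delta_r$ is increasing. So for $r>j$ we have, everywhere,
\[
W_r\ge v_r-4\Delta_r\ge v_{j+1}-4\Delta_{j+1}=v_j-\Big(\frac12+\frac4{128^2}\Big)\Delta_j>v_j-\frac{15}{16}\Delta_j.
\]Since $B_r\subseteq B_{j+1}$, this proves the first half of (b).

\paragraph{The minimizer} The point $c_{J+1}$ lies in $B_J$. By (b), the maximum there is attained by a piece of stage $J$, so $G(c_{J+1})\le v_J-\Delta_J$. The walls make $G$ coercive, so it has a minimizer $u^*$. From $W_J(u^*)\le v_J-\Delta_J$ we get $\|u^*-c_J\|_\infty\le\frac32\beta_J$.

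Coordinate $i$ of the center is zero until stage $r_i=J-m_i+1$. Hence
\[
|u_i^*|\le\sum_{r=r_i}^{J-1}\beta_r+\tfrac32\beta_J\le2\beta_{r_i}.
\]
By the choice of $m_i$,
\[
\beta_{r_i}^2=128^{2(m_i-1)}\cdot40k\epsilon\le\frac{\lambda_i}{L_k}\cdot40k\epsilon=\frac{\lambda_iR^2}{4k}.
\]
Thus $(u_i^*)^2/\lambda_i\le R^2/k$ for each $i\le k$, which proves (c). \hfill$\square$

\end{document}
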